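\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Int}{int}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The soul theorem for globally hyperbolic spacetimes with non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Lorentzian version of the soul theorem of Cheeger and Gromoll. Every geodesically complete, globally hyperbolic spacetime of non-negative curvature in the sense of Andersson and Howard is diffeomorphic to the normal bundle of a compact, spacelike, totally convex submanifold. In contrast to the splitting theorems, no line is assumed, and the Cauchy surfaces may be non-compact. Causal geodesics do not suffice to find the soul, so we first establish a global Toponogov theorem for geodesics of every causal character. We then use it to construct totally convex sets which carry the homotopy type of the spacetime, and show that a minimal such set is a soul. As consequences, the fundamental group is virtually abelian, the Betti numbers are bounded in terms of the dimension, and positive curvature forces the spacetime to be diffeomorphic to Euclidean space.
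\end{abstract}

\tableofcontents

\section{Introduction}

The structure theory of complete Riemannian manifolds of non-negative curvature rests on two results. The splitting theorem describes those which contain a line. The soul theorem of Cheeger and Gromoll \cite{CG}, which extends work of Gromoll and Meyer \cite{GM}, describes all of them. Call a non-empty closed set \emph{totally convex} if it contains every geodesic segment whose endpoints it contains.

\begin{Theorem}\label{thm:CG}
A complete connected Riemannian manifold of non-negative sectional curvature contains a compact, totally convex submanifold without boundary which is a deformation retract, and it is diffeomorphic to the normal bundle of this submanifold.
\end{Theorem}

On the Lorentzian side, the splitting half of this theory is well developed. Its starting point is the following theorem of Beem, Ehrlich, Markvorsen and Galloway \cite{BEMG}.

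\begin{Theorem}\label{thm:BEMG}
A globally hyperbolic spacetime with non-positive sectional curvature on timelike planes which contains a complete timelike line is isometric to $(\R\times N,-dt^2\oplus h)$, where $(N,h)$ is complete and has non-negative sectional curvature.
\end{Theorem}

Beran, Ohanyan, Rott and Solis \cite{BORS} extended this to Lorentzian length spaces. Their global curvature assumption was localised in \cite{BHNR}, and a quantitative version for spacetimes was obtained recently in \cite{GGMOWZ}. All of these results start from a timelike line or a long maximising segment. If the Cauchy surfaces are compact, timelike completeness provides a line, as shown by Ehrlich and Galloway \cite{EG}. If they are not compact, there need not even be a timelike ray. To our knowledge, no counterpart of Theorem \ref{thm:CG} has been available in this case.

We prove such a counterpart. We use the semi-Riemannian notion of non-negative curvature introduced by Andersson and Howard \cite{AH} and characterised by Alexander and Bishop \cite{AB} through local triangle comparison: we write $R\ge0$ if
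\[
\ip{R(v,w)w}{v}\ge0\qquad\text{for all }p\in M\text{ and }v,w\in T_pM.
\]
On timelike planes this is the hypothesis of Theorem \ref{thm:BEMG}, called non-negative timelike curvature in \cite{BORS}. On spacelike planes it says that the sectional curvature is non-negative. Every spacetime covered by Theorem \ref{thm:BEMG} is complete and satisfies $R\ge0$, and so do many which do not split (Remark \ref{rem:examples}).

\begin{Theorem}[Soul]\label{thm:soul}
Let $(M,g)$ be a geodesically complete, globally hyperbolic spacetime with $R\ge0$. Then $M$ contains a compact, connected, spacelike, totally convex submanifold $S$ without boundary such that $M$ is diffeomorphic to the normal bundle of $S$. Moreover, $S$ is acausal and totally geodesic, has non-negative sectional curvature, and is a deformation retract of $M$.
\end{Theorem}

The first obstacle is that causal geodesics do not detect the soul. In the product of the surface $-(1+x^2)dt^2+dx^2$ with a complete non-negatively curved manifold $N$, every causal ray is constant in $N$, because all timelike geodesics of the surface have conjugate points. Thus Busemann functions of causal rays say nothing about $N$, and spacelike rays are needed. However, spacelike geodesics neither minimise nor maximise the energy among curves, even locally. Global triangle comparison is known for timelike triangles \cite{Harris,BHNR}, while the results of \cite{AH,AB} for other geodesics are local or stop at the first conjugate point. Our second theorem removes this restriction. The \emph{energy} of a geodesic $\gamma:[0,1]\to M$ is $\ip{\gamma'}{\gamma'}$.

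\begin{Theorem}[Global comparison]\label{thm:comp}
Let $M$ be as in Theorem \ref{thm:soul}. Among the geodesics joining two given points $x,y$ there is one of least energy, and we denote this energy by $E(x,y)$. The function $E(y,\cdot)$ is continuous, and
\[
r\longmapsto E(y,\beta(r))-r^2\ip{\beta'}{\beta'}
\]
is concave along every geodesic $\beta$. If a geodesic of least energy from $y$ to $z$ has terminal velocity $v$, then
\begin{equation}\label{eq:hinge}
E(y,\exp_zw)\le\ip{v+w}{v+w}\qquad\text{for all }w\in T_zM.
\end{equation}
\end{Theorem}

The second obstacle is that, even with spacelike rays, intersections of half-spaces need not be compact. We show that this happens only if there is a totally convex region separating the past from the future, and we then work inside a minimal such region.

Several ideas are borrowed. Half-spaces of rays and the structure theory of convex sets come from \cite{CG}. The local estimates in Section \ref{sec:basic} are versions of those in \cite{Harris,AH,AB}; convex functions on spacetimes and their relation to geodesic connectedness are studied in \cite{AK}. The use of a minimal counterexample in Section \ref{sec:comp} is modelled on the globalisation theorem of Alexandrov geometry \cite{BGP}. The passage from homotopy type to diffeomorphism type relies on Siebenmann \cite{Sieb} and, in dimension four, adapts an argument of McMillan \cite{McM}.

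We proceed as follows. Section \ref{sec:basic} collects the local estimates and a compactness lemma, and Section \ref{sec:comp} proves Theorem \ref{thm:comp}. Section \ref{sec:convex} treats totally convex sets. In Section \ref{sec:rays} we use rays to find a compact totally convex set with the homotopy type of $M$. Theorem \ref{thm:soul} is proved in Section \ref{sec:proof}, and Section \ref{sec:appl} contains consequences, examples and open problems.

\subsection*{Notation and conventions}

Throughout, $M$ is as in Theorem \ref{thm:soul}. It is smooth and connected, of dimension $n+1\ge2$ and signature $(-,+,\dots,+)$. The sign of $R$ is such that round spheres have $R\ge0$. We write $|w|^2=\ip ww$, which can have either sign. The norm $\|\cdot\|$ and the terms ``bounded'' and ``$\delta$-dense'' refer to a complete auxiliary Riemannian metric. Geodesic segments are parametrised on $[0,1]$ unless stated otherwise. A \emph{half-geodesic} is a non-constant geodesic on $[0,\infty)$.

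We use standard causality theory freely \cite{ON}. In particular, the time separation $\tau$ is finite, continuous and realised by geodesics, $J^+(A)\cap J^-(A)$ is compact for compact $A$, and no causal half-geodesic stays in a compact set.

An \emph{upper support} of $f$ at $x$ is a smooth function $h\ge f$ near $x$ with $h(x)=f(x)$. A continuous function on an interval is concave if at each point it has an upper support with $h''\le0$ there.

\section{Basic theory of spacetimes with non-negative curvature}\label{sec:basic}

\subsection{Local and timelike comparison}

Fix a covering of $M$ by small convex normal neighbourhoods whose pairwise intersections are convex \cite[Ch.~5]{ON}. Two points $x,y$ of a member are joined in it by a unique geodesic, which we call \emph{short}. Its initial velocity is $\log_xy$ and its energy is $e(x,y)$. We take the covering fine enough for the following lemma.

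\begin{Lemma}[Local comparison]\label{lem:local}
Let $P$ be parallel transport along the short geodesic from $x$ to $y$. For $\zeta\in T_xM$ and $\xi\in T_yM$,
\[
\Hess e\big((\zeta,\xi),(\zeta,\xi)\big)\le2|\xi-P\zeta|^2 .
\]
\end{Lemma}
\begin{proof}
Let $\gamma$ be the short geodesic, $\mathsf R=R(\cdot,\gamma')\gamma'$, and $I(V,W)=\int_0^1\ip{V'}{W'}-\ip{\mathsf RV}{W}$. Let $J$ be the Jacobi field with boundary values $\zeta,\xi$, and let $V$ have the same boundary values and satisfy $V''=0$. By the second variation formula, half of the Hessian equals
\[
I(J,J)=I(J,V)=|\xi-P\zeta|^2-\int\ip{\mathsf RJ}{J}+\int\ip{\mathsf RJ}{J-V}.
\]
Since $(J-V)''=-\mathsf RJ$, the last term is at most $c\int\|\mathsf RJ\|^2$. The form $\ip{\mathsf R\cdot}{\cdot}$ is positive semidefinite, so this is at most $c'\sup\|\mathsf R\|\int\ip{\mathsf RJ}{J}$. The constants are locally uniform, and $c'\sup\|\mathsf R\|\le1$ if the neighbourhood is small.
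\end{proof}

\begin{Lemma}[Timelike comparison]\label{lem:time}
Let $\gamma$ be a maximising timelike geodesic from $y$ to $x$. Then $-\tau(y,\cdot)^2$ has an upper support $h$ at $x$ with $\nabla h=2\gamma'(1)$ and $\Hess h\le2g$ at $x$.
\end{Lemma}
\begin{proof}
For small $\xi\in T_xM$, extended to a parallel field along $\gamma$, the curve $s\mapsto\exp_{\gamma(s)}(s\xi)$ is timelike. Let $h(\exp_x\xi)$ be minus the square of its length. The first variation of its squared speed does not depend on $s$, so $h$ agrees with its energy up to second order in $\xi$. The variation formulas give $\nabla h=2\gamma'(1)$ and $\Hess h(\xi,\xi)=2I(s\xi,s\xi)\le2|\xi|^2$.
\end{proof}

Given $y\in M$, choose a future unit timelike $T\in T_yM$ and a small $\varepsilon>0$, and put
\begin{equation}\label{eq:F}
F=\max\{\tau(y_-,\cdot)^2,\tau(\cdot,y_+)^2\},\qquad y_\pm=\exp_y(\pm\varepsilon T).
\end{equation}
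By strong causality, $F(y)=\varepsilon^2$ and the one-sided derivative of $F$ at $y$ in direction $w$ is $2\varepsilon|\ip Tw|$. Where $F>0$ we apply Lemma \ref{lem:time} or its time dual, and where $F=0$ the zero function is a lower support. This gives, for a geodesic $\beta$:
\begin{equation}\label{eq:Fconvex}
F(\beta(r))+r^2|\beta'|^2\ \text{ is convex if $|\beta'|^2\ge0$, or if $F>0$ along $\beta$.}
\end{equation}
In particular, $F\to\infty$ along every null half-geodesic starting at $y$.

\subsection{Geodesics of least energy}

\begin{definition}[Minimal geodesics]
Let $E(x,y)$ be the infimum of the energies of the geodesics from $x$ to $y$, with $\inf\emptyset=\infty$. A geodesic is \emph{minimal} if it attains this infimum.
\end{definition}

The function $E$ is symmetric. It equals $-\tau(x,y)^2$ if $x\ll y$, and it is non-negative if $x$ and $y$ are not timelike related.

\begin{Lemma}[Compactness]\label{lem:compact}
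\begin{enumerate}
\item[]
\item Let $y_k\to y$, let $F$ be as in \eqref{eq:F}, and let $w_k\in T_{y_k}M$ satisfy $0\le|w_k|^2\le c$ and $F(\exp w_k)\le c$. Then $(w_k)$ is bounded.
\item The geodesics of energy at most $c$ with endpoints in a given compact set form a compact family. Hence $E$ is lower semicontinuous, and it is attained wherever it is finite.
\item For $(x,y)$ in a neighbourhood of the diagonal, the short geodesic is the only minimal one.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Otherwise a subsequence of $w_k/\|w_k\|$ converges to a null vector $w\in T_yM$. By \eqref{eq:Fconvex}, $F(\exp sw_k)$ is bounded uniformly in $k$ and $s\in[0,1]$. Thus $F$ is bounded along the half-geodesic $\exp(tw)$, which is impossible.

(ii) For non-timelike geodesics this follows from (i). An unbounded sequence of timelike ones would have a causal half-geodesic in a compact set as a limit.

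(iii) Otherwise, by (ii), a sequence of minimal geodesics which are not short converges to a geodesic loop of non-positive energy. By causality this loop is constant, so the geodesics are eventually short.
\end{proof}

\section{Global comparison for geodesics of every causal character}\label{sec:comp}

In this section we fix $y\in M$ and write $E(x)=E(y,x)$. All minimal geodesics start at $y$.

\begin{definition}[Regular points]
A point is \emph{regular} if it has an open neighbourhood on which $E$ is finite and continuous and the following holds: for every $x$ in it and every minimal geodesic $\gamma$ to $x$, the function $E$ has an upper support $h$ at $x$ with $\nabla h=2\gamma'(1)$ and $\Hess h\le2g$ at $x$.
\end{definition}

The regular set is open. By Lemmas \ref{lem:local}, \ref{lem:time} and \ref{lem:compact}(iii), it contains $y$ and all points with $E<0$. Along a geodesic $\beta$ in the regular set, $E(\beta(r))-r^2|\beta'|^2$ is concave. Together with lower semicontinuity this gives:

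\begin{Lemma}[Hinges in the regular set]\label{lem:hinge}
Let $v$ be the terminal velocity of a minimal geodesic to $z$. If $\exp_z(rw)$ is regular for $0\le r<1$, then $E(\exp_zw)\le|v+w|^2$.
\end{Lemma}

In Riemannian geometry the next lemma is proved by shortening curves. Here we use hinges pointing back towards $y$ instead.

\begin{Lemma}[Interior points]\label{lem:interior}
Let $\gamma$ be a minimal geodesic such that $\gamma(s)$ is regular for $s<1$, and let $0<s<1$. Then $\gamma(s)$ is not conjugate to $y$ along $\gamma$. Moreover, every geodesic from $y$ with initial velocity close to $s\gamma'(0)$ is the unique minimal geodesic to its endpoint. In particular, $E$ is smooth near $\gamma(s)$.
\end{Lemma}
\begin{proof}
The function $E(\gamma(s))-s^2|\gamma'|^2$ is non-positive, concave on $[0,1)$, lower semicontinuous, and zero at $s=0$ and $s=1$. Hence it vanishes, and all initial segments of $\gamma$ are minimal.

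\emph{Uniqueness.} Let $z=\gamma(s)$ and $v=s\gamma'(s)$, and let $\tilde v$ be the terminal velocity of any minimal geodesic to $z$. Then $|\tilde v|^2=|v|^2$. For small $\lambda>0$, Lemma \ref{lem:hinge} gives $(1+\lambda)^2|v|^2\le|\tilde v+\lambda v|^2$, that is, $|\tilde v-v|^2\le0$. For small $\xi\in T_zM$, the geodesic from $z$ with velocity $\xi-v$ lies in the regular set and ends near $y$. Therefore
\begin{equation}\label{eq:back}
e\big(y,\exp_z(\xi-v)\big)\le|\tilde v-v+\xi|^2 .
\end{equation}
The left side is $O(\|\xi\|^2)$. Comparing the terms of order zero and one, we get $\tilde v=v$.

If $z$ is not conjugate to $y$, the remaining assertions follow for this $s$. Indeed, by Lemma \ref{lem:compact}(ii), minimal geodesics to points near $z$ have initial velocities near $s\gamma'(0)$, where $\exp_y$ is a local diffeomorphism.

\emph{Conjugate points.} Suppose that $s_0<1$ is the first conjugate parameter, and let $J\ne0$ be a Jacobi field with $J(0)=0=J(s_0)$. Use the notation above with $s=s_0$, and let $D$ be the differential of $\exp_z$ at $-v$. By \eqref{eq:back}, the quadratic form $|\xi|^2-|D\xi|^2$ is positive semidefinite. The vector $J'(s_0)$ lies in $\ker D$. If $|J'(s_0)|^2\le0$, it would lie in the null space of this form, and so be orthogonal to all of $T_zM$. Hence
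\begin{equation}\label{eq:spacelike}
|J'(s_0)|^2>0 .
\end{equation}

Let $\gamma_\eta$ be a variation of $\gamma$ through geodesics from $y$ with variation field $J$, and fix $s_1>s_0$ close to $s_0$. For $s$ near $s_0$ put
\[
t=s_1-s,\qquad v=s\gamma_\eta'(s),\qquad w=\log_{\gamma_\eta(s)}\gamma(s_1),\qquad \phi_s(\eta)=|v+w|^2 .
\]
If $s<s_0$, then $\gamma_\eta|_{[0,s]}$ is minimal for small $\eta$, so Lemma \ref{lem:hinge} gives $\phi_s(\eta)\ge E(\gamma(s_1))=\phi_s(0)$. Thus $\phi_s''(0)\ge0$, and by continuity $\phi_{s_0}''(0)\ge0$. On the other hand, we have the identity
\begin{equation}\label{eq:identity}
|v+w|^2=(s+t)\Big(\frac{|v|^2}s+\frac{|w|^2}t\Big)-st\,\Big|\frac vs-\frac wt\Big|^2 .
\end{equation}
Let $s=s_0$. The second bracket is the energy integral over $[0,s_1]$ of a broken geodesic with fixed endpoints. Its variation field is $J$ on $[0,s_0]$ and zero afterwards, so its second variation vanishes. Moreover, $v/s-w/t=\eta J'(s_0)+O(\eta^2)$. Hence $\phi_{s_0}''(0)=-2s_0t|J'(s_0)|^2$, which is negative by \eqref{eq:spacelike}. This is a contradiction.
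\end{proof}

\begin{Proposition}[Regularity]\label{prop:regular}
Every point with $E<\infty$ is regular.
\end{Proposition}
\begin{proof}
\emph{Step 1: A minimal counterexample.} Choose $\varepsilon$ in \eqref{eq:F} so small that $\exp_yw$ is regular whenever $w\perp T$ and $|w|^2\le\varepsilon^2$. Put $\psi=F+E$. Non-regular points have $E\ge0$. So by Lemma \ref{lem:compact}, the non-regular points with $\psi\le c$ form a compact set, on which $\psi$ is lower semicontinuous. If the proposition fails, we can therefore choose a non-regular point $x$ with $E_0:=E(x)<\infty$ such that
\begin{equation}\label{eq:min}
\text{every point with }\psi<\psi(x)\text{ is regular.}
\end{equation}

Let $\gamma$ be a minimal geodesic to $x$. The function $F(\gamma(s))+s^2E_0$ is convex, bounds $\psi(\gamma(s))$ from above, and has the values $\varepsilon^2$ at $0$ and $\psi(x)$ at $1$. Either its initial slope is positive, or $\gamma'(0)\perp T$ and hence $E_0>\varepsilon^2$. In both cases $\psi(x)>\varepsilon^2$. Thus $\psi(\gamma(s))<\psi(x)$ for $s<1$, and Lemma \ref{lem:interior} applies to $\gamma$.

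\emph{Step 2: A generating function.} Let $W$ be a small convex neighbourhood of $x$. If $E_0=0$, then $x$ is causally related to $y$, and we take $W\subset\{F>0\}$. The minimal geodesics $\gamma$ to $x$ form a compact family. Fix $s<1$ with $\gamma([s,1])\subset W$ for all of them, put $t=1-s$, and let $Z$ be the compact set of the points $\gamma(s)$.

On a neighbourhood of $Z$, the function $E$ is smooth, $\psi<\psi(x)$, and each point $z$ is reached by a unique minimal geodesic, with terminal velocity $v=\frac12\nabla E(z)$. For such $z$ and for $x'\in W$ put $w=\log_zx'$ and
\[
G(z,x')=\frac{E(z)}s+\frac{e(z,x')}t,\qquad\text{so that}\qquad\nabla_zG=2\Big(\frac vs-\frac wt\Big).
\]
If $\nabla_zG=0$, the two segments form an unbroken geodesic from $y$ to $x'$ of energy $G(z,x')$.

We claim that for $x'=x$ and $z$ near $Z$,
\begin{equation}\label{eq:G}
G(z,x)-\tfrac{st}4|\nabla_zG|^2=|v+w|^2\ge E_0 .
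\end{equation}
The equality is \eqref{eq:identity}. Suppose that $|v+w|^2<E_0$. Put $\beta(r)=\exp_z(rw)$ and $\Phi(r)=F(\beta(r))+|v+rw|^2$. If $E_0>0$, then $w$ is spacelike for $z$ near $Z$, and if $E_0=0$, then $F>0$ along $\beta$. So $\Phi$ is convex by \eqref{eq:Fconvex}. It is smaller than $\psi(x)$ at both ends, hence on all of $[0,1]$. Let $\beta(r_0)$ be the first non-regular point of $\beta$, which exists because $\beta(1)=x$. Lemma \ref{lem:hinge} gives $\psi(\beta(r_0))\le\Phi(r_0)<\psi(x)$, contradicting \eqref{eq:min}.

\emph{Step 3: Elimination of the timelike direction.} Let $\Theta$ be a timelike vector field on $W$, acting on the variable $z$. We have $\Hess_zG\le2g/(st)$, and $\nabla_zG=0$ on $Z\times\{x\}$. Hence $\Theta(\Theta G)<0$ there. Choose a small, relatively compact open neighbourhood $O$ of $Z$ such that \eqref{eq:G} holds on $\overline O$ and $\Theta(\Theta G)<0$ on $\overline O$ for all $x'$ near $x$. Put
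\[
N_{x'}=\{z\in\overline O:\ \Theta G(z,x')=0\}.
\]
Inside $O$ this is a hypersurface transversal to $\Theta$. So a critical point of $G(\cdot,x')|_{N_{x'}}$ in $O$ is a critical point of $G(\cdot,x')$.

On $N_x$ the gradient $\nabla_zG$ is spacelike or zero. By \eqref{eq:G}, $G(\cdot,x)\ge E_0$ on $N_x$. Equality forces $\nabla_zG=0$ and hence $z\in Z$. Thus $G(\cdot,x)>E_0$ on the compact set $N_x\cap\partial O$. By the implicit function theorem, $N_{x'}$ contains points at which $G(\cdot,x')$ tends to $E_0$ as $x'\to x$. Consequently, for $x'$ near $x$, the minimum of $G(\cdot,x')$ on $N_{x'}$ is attained in $O$, and it is the energy of a geodesic from $y$ to $x'$. We conclude that
\begin{equation}\label{eq:upper}
E(x')\le G(z,x')\qquad\text{for all }z\in N_{x'} .
\end{equation}
In particular, $E$ is finite near $x$ and continuous at $x$.

\emph{Step 4: Upper supports.} Let $\alpha$ be a minimal geodesic to a point $x'$ near $x$. By continuity at $x$ and Lemma \ref{lem:compact}(ii), $\alpha$ is close to a minimal geodesic to $x$. Hence $z'=\alpha(s)$ lies in $O$, the segment $\alpha|_{[s,1]}$ is short, and $\alpha|_{[0,s]}$ is minimal by Lemma \ref{lem:interior}. So $z'$ is a critical point of $G(\cdot,x')$ with value $E(x')$.

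Identify $T_{x'}M$ with $T_{z'}M$ by parallel transport along $\alpha$. By the implicit function theorem, there is a smooth function $a(\xi)$ with $a(0)=0$ such that
\[
z(\xi):=\exp_{z'}\big(s\xi+a(\xi)\Theta\big)\in N_{\exp_{x'}\xi}
\]
for small $\xi$. By \eqref{eq:upper}, $h(\exp_{x'}\xi)=G(z(\xi),\exp_{x'}\xi)$ defines an upper support of $E$ at $x'$, and $\nabla h=2\alpha'(1)$. Put $b=da_0(\xi)$. Since $\nabla_zG(z',x')=0$, Lemma \ref{lem:local} and $\Hess E\le2g$ on $O$ give
\[
\tfrac12\Hess h(\xi,\xi)\le\frac{|s\xi+b\Theta|^2}s+\frac{|t\xi-b\Theta|^2}t=|\xi|^2+\frac{b^2|\Theta|^2}{st}\le|\xi|^2 .
\]
These supports also show that $E$ is upper semicontinuous, hence continuous, near $x$. So $x$ is regular, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
If some point were not regular, there would be a short geodesic from a regular point to a non-regular one, since $M$ is connected. Its first non-regular point has $E<\infty$ by Lemma \ref{lem:hinge}, contradicting Proposition \ref{prop:regular}. So all points are regular, and the theorem follows.
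\end{proof}

\begin{Corollary}[No horizons for geodesics]\label{cor:nohorizon}
Every timelike geodesic $c:\R\to M$ satisfies $I^-(c)=I^+(c)=M$.
\end{Corollary}
\begin{proof}
By \eqref{eq:hinge}, $E(x,c(t))\to-\infty$ as $|t|\to\infty$, so $c(t)$ is then timelike related to $x$. Since $c$ leaves compact sets, it starts in $I^-(x)$ and ends in $I^+(x)$.
\end{proof}

\section{Totally convex sets}\label{sec:convex}

\subsection{Structure and homotopy type}

The first lemma is the analogue of the structure theorem for convex sets in \cite[\S1]{CG}. We give a proof which uses only the connection.

\begin{Lemma}[Structure]\label{lem:structure}
A totally convex set $C$ has a relatively open, dense subset $C^\circ$ which is a connected totally geodesic submanifold, with the following properties.
\begin{enumerate}
\item A geodesic from a point of $C^\circ$ to a point of $C$ lies in $C^\circ$, except possibly for its endpoint.
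\item For $x\in C$, the set $\Lambda_x$ of all $w\in T_xM$ with $\exp_x(tw)\in C^\circ$ for small $t>0$ is an open convex cone in a subspace $V_x$. Its closure contains the initial velocities of all geodesics in $C$ starting at $x$. All $V_x$ have the same dimension and signature.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $d$ be the largest dimension of a submanifold of $M$ contained in $C$, and let $C^\circ$ be the union of those of dimension $d$. Let $N$ be one of them, $x\in N$, and let $c\in C$ lie in a convex neighbourhood $W$ of $x$. The map $(t,x')\mapsto\exp_c(t\log_cx')$ sends $(0,1]\times(N\cap W)$ into $C$. It cannot be an immersion at $(1,x)$, so $\log_xc\in T_xN$. Hence $C$, $N$ and $\exp_x(T_xN)$ coincide near $x$, and $C^\circ$ is a totally geodesic submanifold, open in $C$. For fixed $t$ the map is an embedding. This proves (i) for short geodesics, and then in general by subdivision. Density and connectedness follow because any two points are joined by a geodesic.

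Now let $x\in C$ and $O=\log_x(C^\circ\cap W)$. This is a connected $d$-manifold with $tO\subset O$ for $0<t\le1$, and $\Lambda_x=\bigcup_tO/t$. It is totally geodesic for the pullback $\nabla^t$ of the connection under $w\mapsto\exp_x(tw)$. These connections converge to the flat one as $t\to0$, so $O$ is open in a linear subspace $V_x$. Let $w_1,w_2\in\Lambda_x$. For small $t$, the $\nabla^t$-geodesics from $w_2$ to a neighbourhood of $w_1$ in $V_x$ lie in $O/t$, and they converge smoothly to straight segments. So they cover any given point between $w_1$ and $w_2$, and $\Lambda_x$ is convex. The statement on its closure follows from density. Finally, $V_x$ is the parallel translate of a tangent space of $C^\circ$.
\end{proof}

\begin{Lemma}[Small changes]\label{lem:small}
\begin{enumerate}
\item[]
\item For every compact $Z\subset M$ there is $\delta>0$ such that the following holds. If $C'\subset C\subset Z$ are totally convex and $C'$ is $\delta$-dense in $C$, then $C'\hookrightarrow C$ is a homotopy equivalence.
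\item If $C'\subset C$ are totally convex and $\Int C'\ne\emptyset$, then every map $(B^k,\partial B^k)\to(C,C')$ is homotopic, as a map of pairs, to a map into $(\Int C,\Int C')$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Given ordered points $c_i$ in a member of our convex covering and weights $\chi_i$, define their barycentre by successive interpolation along short geodesics. It depends continuously on the weights. It lies in every totally convex set $C$, and in every $C^\circ$, which contains the $c_i$ of positive weight.

(i) Choose $\delta$ such that each $\delta$-ball centred in $Z$ lies in a member of the covering. Cover $C$ by finitely many $\delta$-balls with centres $c_i\in C'$, and take a subordinate partition of unity $\chi_i$. The barycentre defines a map $C\to C'$. Short geodesics join it to the identity within $C$, and on $C'$ they stay within $C'$.

(ii) Use a fine cover of $B^k$ in the same way. Choose $c_i\in\Int C'$ for the sets which meet $\partial B^k$, and $c_i\in\Int C$ for the others.
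\end{proof}

\begin{remark}[Minimal subsets]\label{rem:zorn}
Let $C$ be compact and totally convex, and let $B\subset C$ be any subset. Consider the totally convex sets $C'$ with $B\subset C'\subset C$ for which $C'\hookrightarrow C$ is a homotopy equivalence. The intersection of a chain of them is $\delta$-dense in some member of the chain, so it is again such a set. By Zorn's lemma there is a minimal one.
\end{remark}

\subsection{Convex sets without timelike directions}

Let $C$ be totally convex and suppose that the spaces $V_x$ contain no timelike vectors. Let $L_x$ be the kernel of $g|_{V_x}$. We call $C$ \emph{spacelike} if $L_x=0$ and \emph{null} if $L_x$ is a line.

On $C\times C$ we have $E\ge0$, and $\sqrt E$ is a pseudometric by \eqref{eq:hinge}. Let $\pi:C\to Y$ be the projection to the associated metric space. Its fibres are points or intervals on null geodesics. Minimal geodesics project to shortest paths. By Lemma \ref{lem:compact}(iii), $\pi$ is locally Lipschitz and all geodesics in $C$ project to locally shortest paths. For Alexandrov spaces we refer to \cite{BGP}.

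\begin{Lemma}[The quotient]\label{lem:quotient}
The space $Y$ is a finite-dimensional geodesic space of Alexandrov curvature $\ge0$. Its tangent cone at $\pi(x)$ is the closure of the image of $\Lambda_x$ in the Euclidean space $V_x/L_x$. The map $\pi|_{C^\circ}$ is open.
\end{Lemma}
\begin{proof}
Join $x$ to three points in other fibres by minimal geodesics. By \eqref{eq:hinge}, the three comparison angles at $\pi(x)$ are at most the angles between the initial velocities in $V_x/L_x$. So their sum is at most $2\pi$, which is the defining condition in \cite{BGP}. The dimension is finite because $\pi$ is locally Lipschitz.

For $w,w'\in\Lambda_x$ we have $E(\exp_xtw,\exp_xtw')=t^2|w-w'|^2+o(t^2)$. A proper initial segment of a shortest path is the unique shortest path between its endpoints. So every shortest path from $\pi(x)$ starts as the projection of a minimal geodesic from $x$. This identifies the tangent cone. If $x\in C^\circ$, every direction is represented by a geodesic in $C^\circ$ starting in a fixed complement of $L_x$. Shortest paths with the same direction coincide, so these geodesics cover a neighbourhood of $\pi(x)$.
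\end{proof}

\begin{Lemma}[Flat strips]\label{lem:strip}
Let $C$ be null. Suppose that $C=C^\circ$, or that $C$ is compact and every fibre meets $C^\circ$. Let $\alpha$ be a geodesic in $C^\circ$ with $|\alpha'|^2=1$. Then $\pi\circ\alpha$ extends to a locally shortest path $\beta:\R\to Y$. Moreover, there are an open convex set $\Omega\subset\R^2$ and a map $X:\Omega\to C^\circ$ such that:
\begin{enumerate}
\item for each $s\in\R$, the map $r\mapsto X(s,r)$ is a future directed affine parametrisation of $\pi^{-1}(\beta(s))\cap C^\circ$;
\item $X$ maps straight segments to geodesics, and $\alpha$ is one of these.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $J$ be tangent to $C^\circ$ and $\ell\in L_x$. The vector $R(\ell,J)J$ is tangent to $C^\circ$, so $\ip{R(\ell,J)J}{\ell}=0$. The forms $\ip{R(\cdot,J)J}{\cdot}$ and $\ip{R(\cdot,\ell)\ell}{\cdot}$ are positive semidefinite on $T_xM$. Therefore
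\[
R(\ell,J)J=0=R(J,\ell)\ell .
\]
Let $\ell$ be a parallel future null field along $\alpha$ tangent to $C^\circ$, and put $X(s,r)=\exp_{\alpha(s)}(r\ell)$ for as long as this stays in $C^\circ$. The Jacobi equation and the second identity give $\nabla_r\partial_sX=0$. The first identity then gives $\nabla_r\nabla_s\partial_sX=0$, and so $\nabla_s\partial_sX=0$. Hence $X$ maps straight segments to geodesics. If $C=C^\circ$, then $X$ is defined on $\R^2$ and we are done.

In the compact case, the openness of $\pi|_{C^\circ}$ yields $\eta>0$ such that every direction at every point of $Y$ is represented by a unit speed geodesic $(-\eta,\eta)\to C^\circ$. So $\beta$ extends to $\R$ and has local geodesic lifts, each of which defines a map $X$ as above. The velocity of a lift is determined modulo $L_x$, so any lift is a straight segment in the coordinates defined by another one. The coordinate changes thus have the form $r\mapsto ar+bs+c$ with $a>0$, and the maps fit together on a connected open set $\Omega$. The set of pairs of points of $\Omega$ whose connecting segment lies in $\Omega$ is open, and it is closed by Lemma \ref{lem:structure}(i). So $\Omega$ is convex.
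\end{proof}

\section{Rays, half-spaces and slabs}\label{sec:rays}

\subsection{Rays and half-spaces}

For a half-geodesic $\sigma$ and $x\in M$, the function
\[
h_x(t)=E(x,\sigma(t))-t^2|\sigma'|^2
\]
is concave. So it is either non-decreasing or tends to $-\infty$.

\begin{definition}[Half-spaces and rays]
Let $H_\sigma$ be the set of all $x$ for which $h_x$ is non-decreasing. For a compact set $A$, we call $\sigma$ an \emph{$A$-ray} if $\sigma(0)\in A\subset H_\sigma$.
\end{definition}

\begin{Lemma}[Properties of rays]\label{lem:rays}
Let $A$ be compact and non-empty.
\begin{enumerate}
\item Let $x_k$ leave every compact set, let $p_k$ minimise $E(\cdot,x_k)$ on $A$, and let $\gamma_k$ be minimal from $p_k$ to $x_k$. After affine reparametrisation, a subsequence of $(\gamma_k)$ converges to an $A$-ray. In particular, there are both future and past directed causal $A$-rays.
\item If $\sigma$ is an $A$-ray, then $H_\sigma$ is totally convex, and $\exp_{\sigma(0)}w\notin H_\sigma$ whenever $\ip w{\sigma'(0)}>0$.
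\item If $\sigma$ is moreover future causal, then $M\setminus H_\sigma$ is a past set with $I^-(\sigma(0))\subset M\setminus H_\sigma\subset I^-(\sigma)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) By completeness $\|\gamma_k'(0)\|\to\infty$. Let $\sigma'(0)$ be a limit of the vectors $\gamma_k'(0)/\|\gamma_k'(0)\|$. For $a\in A$, the concave function $E(a,\gamma_k(s))-s^2|\gamma_k'|^2$ equals $E(a,p_k)$ at $s=0$ and is non-negative at $s=1$. So it is bounded below independently of $k$, and hence $h_a$ is bounded below. If $x_k\in J^+(A)$, then $\gamma_k$ is future causal for large $k$, and dually.

(ii) The set $H_\sigma$ is closed because $E$ is continuous in each variable. For a geodesic $\beta$, Theorem \ref{thm:comp} gives
\[
h_{\beta(r)}\ge(1-r)h_{\beta(0)}+rh_{\beta(1)}-r(1-r)|\beta'|^2,
\]
so $H_\sigma$ is totally convex. The function $h_{\sigma(0)}$ is non-positive, non-decreasing and zero at $0$. So it vanishes, and the initial segments of $\sigma$ are minimal. Now \eqref{eq:hinge} gives $h_{\exp w}(t)\le|w|^2-2t\ip w{\sigma'(0)}$.

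(iii) The first inclusion follows from (ii). If $x\notin H_\sigma$, then $E(x,\sigma(t))\to-\infty$, so $x\ll\sigma(t)$ for large $t$. For such $t$ and for $x'\ll x$ we have $h_{x'}(t)\le h_x(t)$.
\end{proof}

\subsection{Slabs}

\begin{definition}[Slabs]
A \emph{slab} is a totally convex set $K$ together with a decomposition of $M\setminus K$ into a non-empty open past set $P$ and a non-empty open future set $Q$ which are disjoint.
\end{definition}

By Corollary \ref{cor:nohorizon}, every complete future timelike geodesic starts in $P$ and ends in $Q$. It meets each of the achronal sets $\partial P,\partial Q\subset K$ exactly once, at a time which depends continuously on the geodesic. Following the geodesics issuing from a timelike vector field, we see that $K$ is a deformation retract of $M$.

Order the slabs by inclusion of the pairs $(P,Q)$. The union of a chain is again such a pair, since $M$ is connected. From now on, let $K$ be a slab for which $(P,Q)$ is maximal, and put $K=M$ if there is no slab. The aim of this subsection is the following result.

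\begin{Proposition}[A compact core]\label{prop:core}
There is a compact totally convex set $C_0\subset K$ whose inclusion into $M$ is a weak homotopy equivalence.
\end{Proposition}

\begin{proof}[Proof when $\Int K\ne\emptyset$]
For a non-empty compact set $A\subset\Int K$, let $A^*$ be the intersection of $K$ with the half-spaces of all $A$-rays. It is totally convex and contains $A$.

\emph{Claim 1: $A^*$ is compact.} Otherwise Lemma \ref{lem:rays}(i), applied to points $x_k\in A^*$, gives an $A$-ray $\sigma$ which lies in $A^*\subset H_\sigma$. By Lemma \ref{lem:rays}(ii) it is not spacelike, so we may assume that it is future causal. If $K$ is a slab, then $\sigma$ misses $Q$, and so does $I^-(\sigma)$. Adding $M\setminus H_\sigma$ to $P$ then gives a slab whose pair is strictly larger, since $\sigma(0)\in\Int K$. If $K=M$, take a past causal $A$-ray $\eta$. Since $\sigma\subset H_\eta$, the sets $M\setminus H_\sigma$ and $M\setminus H_\eta$ are disjoint, and $H_\sigma\cap H_\eta$ is a slab. Both cases contradict the choice of $K$.

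Fix a compact set $A_0\subset\Int K$ with non-empty interior, and put $C_0=A_0^*$.

\emph{Claim 2: If $C$ is compact and totally convex and $A_0\subset C\subset K$, then $C\cap C_0\hookrightarrow C$ is a homotopy equivalence.} Let $C'$ be a minimal set as in Remark \ref{rem:zorn}, with $B=C\cap C_0$, and suppose that $C'\not\subset C_0$. Then there are an $A_0$-ray $\sigma$ and a point $z\in\Int C'\setminus H_\sigma$. Choose a finite set $A_1\subset\Int C'$ which contains $z$ and is $\delta$-dense in $C'$, and put $A=A_1\cup(C'\cap H_\sigma)$.

For $a\in C'\cap H_\sigma$ we have $h_a(k)\ge h_a(0)$, which is bounded below uniformly in $a$. On the other hand $h_z(k)\to-\infty$. So for large $k$ the minimum of $E(\cdot,\sigma(k))$ on $A$ is attained in $A_1$. By Lemma \ref{lem:rays}(i) there is an $A$-ray $\eta$ starting in $\Int C'$. The set $C'\cap H_\eta$ contains $C\cap C_0$, is $\delta$-dense in $C'$, and differs from $C'$ by Lemma \ref{lem:rays}(ii). In view of Lemma \ref{lem:small}(i), this contradicts minimality.

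Finally, consider a map $(B^k,\partial B^k)\to(K,C_0)$. By Lemma \ref{lem:small}(ii) we may assume that its image lies in a compact set $A$ with $A_0\subset A\subset\Int K$. By Claim 2 for $C=A^*$, it can be deformed into $C_0$ relative to the boundary.
\end{proof}

\begin{proof}[Proof when $\Int K=\emptyset$]
If $x\ll x'$ were points of $K$, then $I^+(x)\cap I^-(x')\subset K$. So $K$ is achronal, and it follows that $K=\partial P$. Thus $K$ is a topological hypersurface without boundary, and $K=K^\circ$ by Lemma \ref{lem:structure} and invariance of domain. It is spacelike or null.

In the first case $Y=K$. In the second case the fibres of $\pi$ are complete null geodesics, so $Y$ is the intersection of $K$ with a smooth spacelike Cauchy surface, and $K\cong\R\times Y$. Either way, $Y$ is a geodesically complete Riemannian manifold, of non-negative curvature by Lemma \ref{lem:quotient}. Let $Y_0\subset Y$ be given by Theorem \ref{thm:CG}. If $K$ is spacelike, take $C_0=Y_0$. If $K$ is null, it suffices to find a continuous section of $\pi$ over $Y_0$ with totally convex image.

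Fix a smooth section $f$ over $Y_0$ and a smooth future null field $\ell$ along it, tangent to $K$. A function $D$ on $Y_0$ defines the section $f_D=\exp_f(-D\ell)$. Over a unit speed geodesic $\beta$ of $Y_0$ we use the coordinates $(s,r)\in\R^2$ of Lemma \ref{lem:strip}. In them $f$ is the graph of a function $r_0(s)$, we have $\ell=\lambda(s)\partial_r$, and $f_D$ is the graph of $r_0-\lambda D$. Normalise $r_0(0)=r_0'(0)=0$ and $\lambda(0)=1$. By compactness, $r_0$, $\lambda$ and $1/\lambda$ are then bounded in $C^2([-1,1])$, uniformly in $\beta$.

\emph{Claim: For each $j\ge1$ there is a continuous function $D_j\ge j$ such that, over every $\beta$ and in the sense of upper supports,}
\begin{equation}\label{eq:Dj}
(\lambda D_j)''\le r_0''+2\lambda/j .
\end{equation}
By Corollary \ref{cor:nohorizon} there is a future timelike geodesic $c$ with $c(0)\in K$ and $f(Y_0)\subset I^-(c(1))$. The function
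\[
u_t(p,D)=-E\big(c(t),\exp_{f(p)}(-D\ell)\big)
\]
is convex in $t$ and convex in $D$. We have $u_1(p,0)>0$, and $u_1(p,D)\le0$ for all $p$ once $D$ is sufficiently negative. So there is $a>0$ with $u_1(p,D)\ge aD$ for $D\ge0$. Since $K$ is achronal, $u_0\le0$, and hence $u_t\ge tu_1$ for $t\ge1$. Fix $t$ such that $u_t(p,D)\ge2jD$ for $D\ge0$.

Choose $\kappa$ larger than $2u_t(p,0)$ and $u_t(p,j)$ for all $p$, and define $D_j(p)>j$ by $u_t(p,D_j(p))=\kappa$. Then $D_j\le\kappa/(2j)$, so every slope of $u_t(p,\cdot)$ at $D_j(p)$ is at least $j$. In the coordinates $(s,r)$, the function $u_t+(s-s_0)^2$ is convex for each $s_0$. Put $\rho=r_0-\lambda D_j$. A supporting affine function at $(s_0,\rho(s_0))$ gives
\[
u_t(s,r)+(s-s_0)^2\ge\kappa+b(s-s_0)-\mu\,(r-\rho(s_0)),\qquad\mu\ge j/\lambda(s_0).
\]
Setting $r=\rho(s)$, we obtain a lower support of $\rho$ at $s_0$ with second derivative $-2/\mu$. This proves the claim.

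The functions $\lambda D_j$ are non-negative, and their second derivatives are uniformly bounded above on $[-1,1]$. So their one-sided derivatives at $0$ are bounded in absolute value by $D_j(\beta(0))$ plus a constant. Hence the functions $D_j/\max D_j$ are equi-Lipschitz. A subsequence converges to a function $D\ge0$ with maximum $1$ such that $\lambda D$ is concave on $\R$, and hence constant, over every $\beta$. It follows that $D$ is positive and smooth. Replacing $\ell$ by $D\ell$ and applying the claim again, we may assume that $\lambda\equiv1$.

Now the $D_j$ are uniformly semiconcave on the closed manifold $Y_0$. So the functions $D_j-\min D_j$ are uniformly bounded and equi-Lipschitz. By \eqref{eq:Dj}, a subsequential limit $D^-$ has the property that $r_0-D^-$ is convex over every $\beta$. Time-dually, there is $D^+$ such that $r_0-D^+$ is concave over every $\beta$. Then $D^--D^+$ is bounded and concave along geodesics, hence constant. So $f_{D^-}$ is a straight line in every strip. A geodesic between two of its points lies in $\pi^{-1}(Y_0)$ and, unless it is constant, is a straight segment in a strip. So the image $C_0$ of $f_{D^-}$ is totally convex.
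\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{The soul}

Let $C_0$ be as in Proposition \ref{prop:core}. By Remark \ref{rem:zorn} there is a totally convex set $S\subset C_0$ which is minimal among those whose inclusion into $C_0$ is a homotopy equivalence. By Lemma \ref{lem:small}(i), there is $\delta>0$ such that
\begin{equation}\label{eq:minimal}
\text{no proper totally convex subset of $S$ is $\delta$-dense in $S$.}
\end{equation}

\begin{Proposition}[Minimal sets are souls]\label{prop:soul}
The set $S$ is a compact spacelike submanifold without boundary.
\end{Proposition}
\begin{proof}
\emph{There are no timelike directions.} Suppose that the spaces $V_x$ contain timelike vectors. Let $A\subset S^\circ$ be finite and $\delta$-dense in $S$, and let $\sigma$ be a future causal $A$-ray. Then $S$ meets $I^-(\sigma(0))$, so $S\cap H_\sigma$ contradicts \eqref{eq:minimal}. Hence the quotient $\pi:S\to Y$ is defined, and $Y$ is a compact Alexandrov space of curvature $\ge0$.

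\emph{The quotient has no boundary.} By a theorem of Perelman (see \cite[Thm.~3.3.1]{Pet}), in a finite-dimensional Alexandrov space of curvature $\ge0$ with non-empty boundary, the distance to the boundary is concave along shortest paths. So if $\partial Y\ne\emptyset$, the function $\rho=\operatorname{dist}(\partial Y,\pi(\cdot))$ is concave along all geodesics in $S$. It vanishes somewhere and is positive on $S^\circ$. For small $\eta>0$ the set $\{\rho\ge\eta\}$ contradicts \eqref{eq:minimal}.

Thus no tangent cone of $Y$ has boundary. By Lemma \ref{lem:quotient}, the convex cone $\Lambda_x$ has dense image in $V_x/L_x$, and so it projects onto $V_x/L_x$. Therefore $\Lambda_x$ meets $L_x$ for every $x\in S$. If $S$ is spacelike, this says that $S=S^\circ$, and we are done.

\emph{There are no null directions.} If $S$ is null, we have just shown that every fibre meets $S^\circ$. The fibres are compact null segments. Their endpoints vary continuously, because $S$ is closed and $S^\circ$ is a manifold. Let $\theta:S^\circ\to(0,1)$ be the future directed affine parameter on each fibre, normalised to run from $0$ to $1$. Each convex set $\Omega$ in Lemma \ref{lem:strip} lies over the whole $s$-axis and has bounded fibres, so it is the region between two parallel lines. Hence $\theta$ is affine along every geodesic in $S^\circ$. For small $\eta>0$, the compact set $\{\eta\le\theta\le1-\eta\}$ contradicts \eqref{eq:minimal}.
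\end{proof}

Being totally convex, $S$ is totally geodesic, and it has non-negative curvature by the Gauss equation. It is acausal, because it contains no causal geodesic. By Whitehead's theorem it is a deformation retract of $M$, and in particular it is connected.

\subsection{The diffeomorphism type}

By \cite{BS}, $M$ is diffeomorphic to $\R\times\Sigma$, where $\Sigma$ is a Cauchy surface and the $\R$-lines are timelike. Since $S$ is spacelike and acausal, the projection embeds it in $\Sigma$. After a shear along the $\R$-lines we may assume that $S\subset\{0\}\times\Sigma$. Theorem \ref{thm:soul} thus follows from a purely topological statement.

\begin{Proposition}[Multiplying by a line]\label{prop:top}
Let $\Sigma$ be a connected $n$-manifold without boundary and $S\subset\Sigma$ a compact submanifold without boundary whose inclusion is a homotopy equivalence. Then $M=\R\times\Sigma$ is diffeomorphic to the normal bundle of $S$ in $M$.
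\end{Proposition}

We use two published results.
\begin{itemize}
\item[(A)] \emph{Open collar theorem} \cite{Sieb}. Let $W$ be a one-ended smooth manifold of dimension at least $5$ with compact boundary. Suppose that $\partial W\hookrightarrow W$ is a homotopy equivalence, and that there are arbitrarily small connected neighbourhoods $N$ of infinity for which $\pi_1(N)\to\pi_1(W)$ is an isomorphism. Then $W$ is diffeomorphic to $\partial W\times[0,\infty)$.
\item[(B)] Let $Z$ be a compact connected $3$-manifold with a boundary component $G$ such that $\pi_1(G)\to\pi_1(Z)$ is an isomorphism. Then $Z$ is obtained by removing finitely many open balls from $S^3$ if $G$ is a sphere, and from $G\times[0,1]$ otherwise. This is \cite[Thm.~10.2]{Hempel} combined with the Poincar\'e conjecture, proved by Perelman (see \cite{MT}), and with \cite{Liv} if $G$ is a projective plane.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:top}]
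If $\dim S=n$, then $S=\Sigma$. For $n\le2$ the statement follows from the classification of curves and surfaces. So let $n\ge3$ and $\dim S<n$, in which case $\Sigma$ is not compact. Let $U$ be a closed tubular neighbourhood of $S$ in $M$, and put $W=M\setminus\Int U$. We shall use the decomposition
\begin{equation}\label{eq:cover}
M\setminus S=B_+\cup B_-,\qquad B_\pm=\big(\R\times(\Sigma\setminus S)\big)\cup\big(\{\pm t>0\}\times\Sigma\big).
\end{equation}
Here $B_\pm\simeq\Sigma$ and $B_+\cap B_-\simeq\Sigma\setminus S$.

\emph{Step 1: $\partial W\hookrightarrow W$ is a homotopy equivalence.} If $\dim S\le n-2$, the inclusion is an isomorphism on $\pi_1$ by general position, and on the homology of the universal covers by excision.

If $\dim S=n-1$, cut $\Sigma$ along $S$. For each resulting component $\Sigma'$, the inclusion $\partial\Sigma'\hookrightarrow\Sigma'$ is a homotopy equivalence. Indeed, the universal cover $\tilde S$ separates $\tilde\Sigma$ into two halves $\tilde\Sigma_\pm$. These are simply connected by van Kampen's theorem, and $H_*(\tilde\Sigma_+,\tilde S)\oplus H_*(\tilde\Sigma_-,\tilde S)=H_*(\tilde\Sigma,\tilde S)=0$. So replacing $\Sigma$ by a tubular neighbourhood of $S$ changes the homotopy type of none of the pieces in \eqref{eq:cover}, and the assertion follows.

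\emph{Step 2: $n\ge4$.} Exhaust $\Sigma$ by compact connected submanifolds $\Sigma_j$ which contain $S$ in their interior, such that all components of $\Sigma\setminus\Sigma_j$ are unbounded. Let $\Sigma'$ be as above if $\dim S=n-1$, and put $\Sigma'=\Sigma$ otherwise. Let $O$ be a component of $\Sigma\setminus\Sigma_j$ in $\Sigma'$, and let $\hat\Sigma\to\Sigma'$ be the covering given by the image of $\pi_1(O)$. Then $O$ lifts to $\hat\Sigma$, and its frontier is a closed hypersurface. The group $H_{n-1}(\hat\Sigma;\mathbb Z_2)$ is zero or generated by $\partial\hat\Sigma$. Since $O$ is unbounded, the complement of its lift must be compact. Hence the covering is trivial, and $O$ is the only component in $\Sigma'$.

So $\Sigma\setminus\Sigma_j\hookrightarrow\Sigma\setminus S$ is a bijection on components, and corresponding components have the same image in $\pi_1(\Sigma)$. Decompose $N_j=M\setminus([-j,j]\times\Sigma_j)$ as in \eqref{eq:cover}. Van Kampen's theorem shows that $\pi_1(N_j)\to\pi_1(M\setminus S)$ is an isomorphism. By (A), $W$ is an open collar, which proves the proposition in this case.

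\emph{Step 3: $n=3$.} It suffices to show that every compact subset of $M$ lies in the interior of a closed tubular neighbourhood of $S$, since the region between two nested ones is a product. Put $X=S$ if $\dim S=2$, and $X=\emptyset$ otherwise. Let $N\subset\Sigma$ be a compact $3$-manifold containing $S$ in its interior.

By the loop theorem, finitely many compressions make the boundary of $N$ $\pi_1$-injective in $\Sigma\setminus X$. Call the result $N'$. Each compression adds a $2$-handle or removes a $1$-handle. Reverse these steps, making each restored $1$-handle thin and putting it in general position. This shows that an isotopy fixing $X$ carries $N$ into a manifold obtained from a neighbourhood of $N'$ by attaching $1$-handles.

We claim that $N'$ lies in a disjoint union of balls and a tubular neighbourhood of $X$. If $\dim S\le1$, then $\pi_1(\Sigma)$ is trivial or $\mathbb Z$, and $\pi_2(\Sigma)=0$. So the components of $\partial N'$ are null-homotopic spheres. They bound balls by the Poincar\'e conjecture, and these balls cover $N'$ since $\Sigma$ is not compact. If $\dim S=2$, let $G$ be a component of $\partial N'$ in $\Sigma'$. Modulo $2$, it is homologous to $\partial\Sigma'$ or to zero. In the first case, the two surfaces cobound a region $Z$ with $\pi_1(\partial\Sigma')\cong\pi_1(Z)$, which is a collar by (B). In the second case $G$ bounds a region $Z$. Since the complement of $Z$ carries all of $\pi_1(\Sigma')$, van Kampen's theorem gives $\pi_1(G)\cong\pi_1(Z)$, and $Z$ is a ball by (B). This proves the claim.

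Thus, after an isotopy fixing $X$, the set $[-j,j]\times N$ lies in a tubular neighbourhood of $X$ with $0$- and $1$-handles attached. Shrink this neighbourhood and move the $0$-handles into $\Int U$. The cores of the $1$-handles are homotopic into $\Int U$ within $M\setminus X$, relative to their ends. This follows from Step 1 if $X=S$, and from the hypothesis if $X=\emptyset$. In dimension $4$, general position turns such a homotopy into an ambient isotopy. Making the handles thin, we obtain a diffeomorphism $\varphi$, isotopic to the identity and fixing $X$, with $\varphi([-j,j]\times N)\subset\Int U$.

If $\dim S\le1$, then $\varphi|_S$ is homotopic to the inclusion within $\Int U$, and hence isotopic to it there. So in all cases we may assume that $\varphi$ fixes $S$. Then $\varphi^{-1}(U)$ is the required tubular neighbourhood.
\end{proof}

This completes the proof of Theorem \ref{thm:soul}.

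\section{Applications and Outlook}\label{sec:appl}

Theorem \ref{thm:soul} transfers the known topological restrictions on closed non-negatively curved manifolds to spacetimes.

\begin{Corollary}[Topology]
Let $M$ be as in Theorem \ref{thm:soul}.
\begin{enumerate}
\item The group $\pi_1(M)$ is finitely generated and has an abelian subgroup of finite index.
\item The sum of the Betti numbers of $M$ is bounded by a constant depending only on $n$.
\item If $\dim M=4$ and the Cauchy surfaces are not compact, then $M$ is diffeomorphic to a vector bundle over a point, a circle, a sphere, a projective plane, a torus or a Klein bottle.
\end{enumerate}
\end{Corollary}
\begin{proof}
For the closed manifold $S$, (i) is proved in \cite{CG} and (ii) in \cite{Gromov}. In (iii) we have $\dim S\le2$, and the Gauss--Bonnet theorem applies.
\end{proof}

Read contrapositively, this is a singularity theorem: a globally hyperbolic spacetime with $R\ge0$ which violates one of these conditions is geodesically incomplete. We also obtain the analogue of the theorem of Gromoll and Meyer \cite{GM}.

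\begin{Corollary}[Positive curvature]\label{cor:positive}
Let $M$ be as in Theorem \ref{thm:soul}, and suppose that $\ip{R(v,w)w}{v}>0$ whenever $v,w$ are linearly independent. Then $M$ is diffeomorphic to $\R^{n+1}$.
\end{Corollary}
\begin{proof}
Let $\sigma$ be an $S$-ray, $p=\sigma(0)$ and $w=\sigma'(0)$. By Lemma \ref{lem:rays}(ii), $w\perp T_pS$. Let $v\in T_pS$. Since $\exp_p(tv)\in H_\sigma$, we have for small $t>0$
\[
e(\exp_ptv,\exp_ptw)\ge t^2|v|^2+t^2|w|^2=t^2|v-w|^2 .
\]
The left side equals $t^2|v-w|^2-\frac13t^4\ip{R(v,w)w}{v}+O(t^5)$. Hence $v$ and $w$ are linearly dependent, so $v=0$ and $S$ is a point.
\end{proof}

\begin{remark}[Examples]\label{rem:examples}
Let $(N,h)$ be complete with non-negative sectional curvature, and let $\phi\ge1$ be a smooth convex function on $N$ with bounded gradient. The metric $-\phi^2dt^2+h$ is geodesically complete and globally hyperbolic. Its curvature form is that of $h$ plus $\phi\Hess\phi(z,z)$, where $z$ is the $N$-component of $dt(v)w-dt(w)v$. So $R\ge0$. If $\Hess\phi>0$, the spacetime does not split and hence has no timelike line. If moreover $h$ has positive curvature, Corollary \ref{cor:positive} applies. Time-dependent examples are the waves $-2\,du\,dv-a(u)\phi\,du^2+h$ with $a\ge0$ smooth, which are globally hyperbolic by \cite{FS}. Further examples arise as products with complete non-negatively curved Riemannian manifolds.

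Neither global hypothesis can be dropped, even for flat metrics. Quotients of the Milne cone by cocompact torsion-free hyperbolic lattices are globally hyperbolic and future timelike complete. Margulis spacetimes \cite{Mar} are geodesically complete. In both cases the fundamental group is not virtually abelian.
\end{remark}

Three questions remain open. First, our proof uses the curvature bound on spacelike planes, through Lemma \ref{lem:local}, and we do not know whether the bound on timelike planes alone suffices for Theorem \ref{thm:soul}. Second, we have worked with smooth spacetimes only. A version for the Lorentzian length spaces of \cite{BORS} would require a synthetic substitute for $E$ on spacelike pairs, and Theorem \ref{thm:comp} suggests a property to ask of it. Third, Perelman's solution of the soul conjecture \cite{Per} suggests that positivity at a single point should be enough in Corollary \ref{cor:positive}. His argument uses a distance non-increasing retraction onto the soul, for which we have no Lorentzian replacement.

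\end{document}
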